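\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{\bf{Definition}}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}

\title[Obstacles to uniqueness]{Obstacles to uniqueness in percolation and the first $L^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniqueness threshold $p_u$ of a Cayley graph is the parameter above which Bernoulli percolation has exactly one infinite cluster. Hutchcroft and Pan conjectured that, for non-amenable groups, failure of uniqueness at $p_u$ itself is characterized by the vanishing of the first $L^2$-Betti number. We prove that vanishing implies non-uniqueness at $p_u$ for every finitely presented non-amenable group, and we disprove the converse with an explicit finitely presented group.
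\end{abstract}
\maketitle

\section{Introduction}

We begin with the notion of an \emph{obstacle to uniqueness}, introduced by Hutchcroft and Pan \cite{HP}. In Bernoulli percolation with parameter $p$, the edges of a graph are open independently with probability $p$. The components of the open subgraph are called \emph{clusters}.

\begin{Definition}\label{d1}
Let $G$ be an infinite subgroup of a finitely generated group $\widetilde G$, and let $\Gamma$ be a Cayley graph of $\widetilde G$. We say that $G$ \emph{has uniqueness at $p$} if almost surely exactly one cluster of $\Gamma$ has infinite intersection with $G$. The infimum of such $p$ is denoted by $p_u(G;\Gamma)$. The group $G$ is an \emph{obstacle to uniqueness} if, for every choice of $\widetilde G$ and $\Gamma$, it does not have uniqueness at $p_u(G;\Gamma)$.
\end{Definition}

For $G=\widetilde G$ one gets the usual threshold $p_u$. The question of how many infinite clusters there are at $p_u$ goes back to Benjamini and Schramm \cite[Question~5]{BS1}. There is exactly one for non-amenable planar Cayley graphs \cite{BS2}, and for groups with infinitely many ends, where $p_u=1$. Uniqueness at $p_u$ fails for non-amenable direct products of infinite groups \cite{Sc,Pe,GT}, for Kazhdan groups \cite{LS}, and for groups with an amenable $wq$-normal subgroup of exponential growth \cite{HP}.

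In all these examples the answer is determined by the first $L^2$-Betti number $\beta_1(G)$. Hutchcroft and Pan \cite[\S1.2]{HP} conjectured that \emph{an infinite finitely generated group $G$ is an obstacle to uniqueness if and only if $\beta_1(G)=0$ and $G$ is not virtually cyclic}. They noted that no implication between the value of $\beta_1$ and uniqueness at $p_u$ was known in either direction.

We decide both implications for finitely presented non-amenable groups. \emph{Every finitely presented non-amenable group with $\beta_1(G)=0$ is an obstacle to uniqueness} (Theorem~\ref{thm:zero}). This applies, for instance, to all groups $F_n\rtimes\ZZ$ and all lattices in $\mathrm{SU}(n,1)$ with $n\ge2$. On the other hand, \emph{there are finitely presented obstacles to uniqueness with arbitrarily large $\beta_1$} (Theorem~\ref{thm:positive}), so the conjecture as stated is false. We do not decide its ``if'' part for infinitely presented groups or for groups of subexponential growth. The inequality $p_c<p_u$, recently announced for all non-amenable Cayley graphs \cite{OA}, is not used. Combined with it, Theorem~\ref{thm:zero} shows that the Cayley graphs of the groups in question have infinitely many infinite clusters at $p_u$.

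One of our tools appears in Golan's construction of a group with Tarski number $5$ \cite{Go} (see also \cite{EGS}). There a large value of $\beta_1$ provides a random forest of large expected degree, and counting the edges of the forest inside a finite set gives an expansion inequality of Hall type. We use this count in Lemma~\ref{lem:tail} and in Theorem~\ref{thm:positive}. We also prove a bound in the opposite direction, from forests to $\beta_1$. Below $p_u$ the open subgraph contains a forest of bridges, and its density bounds $\beta_1$ from below, up to an error coming from the places where three infinite clusters meet (Proposition~\ref{prop:Betti}). The error is controlled by a new inequality, which says that if two clusters rarely meet then three meet far more rarely (Lemma~\ref{lem:three}).

The use of $L^2$-Betti numbers for percolation clusters is due to Gaboriau \cite{Ga}. The results closest to Lemma~\ref{lem:three} that we know are the three-point inequalities of Gladkov and Zimin \cite{GZ} and Gladkov \cite{Gl}. Its proof is modelled on Shearer's inequality, and computes relative entropy along an exploration as in Dewan and Muirhead \cite{DM}. Standard facts about percolation and $L^2$-Betti numbers can be found in \cite{LP} and \cite{Lu}.

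\section{Obstacles with vanishing first $L^2$-Betti number}

From now on $G\le\widetilde G$ and $\Gamma$ are as in Definition~\ref{d1}, $G$ is finitely generated, and $d$ is the degree of $\Gamma$. Give the edges of $\Gamma$ independent labels $U_e$, uniform in $[0,1]$, and put $\omega_p=\{e: U_e<p\}$. Then $\omega_p$ is Bernoulli percolation and $\omega_p=\bigcup_{p'<p}\omega_{p'}$. Further independent labels on the vertices are used to break ties. A random object is \emph{invariant} if it is a measurable $G$-equivariant function of the labels. If $Z$ is a $G$-set with finite stabilizers and finitely many orbits, the \emph{density} of an invariant subset $A\sub Z$ is
$$\dens(A)=\sum_{z\in G\backslash Z}\frac{\PP(z\in A)}{|G_z|}.$$
The mass transport principle for such $G$-sets holds with the same weights $1/|G_z|$.

Let $\Gamma_L$ be the subgraph of $\Gamma$ induced by the vertices at distance at most $L$ from $G$. For large $L$ it is connected, and we then call it a \emph{tube}. The group $G$ acts on the vertices of a tube freely and with finitely many orbits. If $G=\widetilde G$, the only tube is $\Gamma$.

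Uniqueness will always be detected by the following criterion \cite[Theorem~1.4]{HP}, which for $G=\widetilde G$ is due to Lyons and Schramm \cite{LS}.

\begin{Lemma}\label{lem:LRO}
An infinite subgroup $H\le\widetilde G$ has uniqueness at $p$ if and only if
$$\inf_{x,y\in H}\PP(x\text{ and }y\text{ are connected in }\omega_p)>0.$$
In particular, $H$ has uniqueness at every $p>p_u(H;\Gamma)$.
\end{Lemma}

The next two lemmas adapt known theorems to our setting.

\begin{Lemma}\label{lem:BB}
If $G$ is finitely presented and one-ended, then $p_u(G;\Gamma)<1$.
\end{Lemma}

\begin{proof}
Let $\Delta$ be a Cayley graph of $G$. Babson and Benjamini \cite{BB} proved that $p_u(\Delta)<1$. Join the ends of each edge $f$ of $\Delta$ by a geodesic $\gamma_f$ in $\Gamma$. Some $M$ bounds both the lengths of these geodesics and the number of them through any edge. For each pair $(f,e)$ with $e\in\gamma_f$ toss an independent coin with success probability $s$. Open $f$ if all its coins succeed, and open $e$ if at least one of its coins succeeds. The edges of $\Delta$ are then open independently with probabilities at least $s^M$, and those of $\Gamma$ are open independently with probabilities at most $p=1-(1-s)^M$. If $f$ is open, so is $\gamma_f$. Choose $s<1$ with $s^M>p_u(\Delta)$. Lemma~\ref{lem:LRO}, applied first to $\Delta$ and then to $\Gamma$, shows that $G$ has uniqueness at $p<1$.
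\end{proof}

\begin{Lemma}\label{lem:meet}
Let $\Lambda$ be a tube and $0<p<1$. There is an invariant choice of a vertex $m(K,K')\in K\cap\Lambda$ for every ordered pair of distinct infinite clusters $K,K'$ of $\omega_p$ which meet $\Lambda$.
\end{Lemma}

\begin{proof}
It suffices to show that, almost surely, for each $k$ only finitely many vertices of $K\cap\Lambda$ are within $\Lambda$-distance $k$ of $K'\cap\Lambda$, since we can then take a closest one.

Suppose that for some $k$, with positive probability, some pair violates this. Open all but the last edge of a shortest path in $\Lambda$ from $K$ to $K'$. This enlarges $K$ and does not change $K'$. As there are countably many finite paths, with positive probability some violating pair is joined by an edge of $\Lambda$. By Tim\'ar's theorem \cite{Ti}, in Bernoulli percolation on a Cayley graph almost surely any two infinite clusters are joined by only finitely many edges. Hence the set $M(K,K')$ of vertices of $K$ adjacent in $\Lambda$ to $K'$ is finite. Let each $x\in K\cap\Lambda$ divide a unit mass equally among $M(K,K')$, for every $K'$ within $\Lambda$-distance $k$ of $x$ for which this set is non-empty. The mass sent by a vertex is bounded, while with positive probability some vertex receives infinite mass. This contradicts the mass transport principle.
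\end{proof}

We shall work with two parameters $0<p_0<p<1$. The \emph{state} of an edge is $0$ if it lies in $\omega_{p_0}$, it is $1$ if it lies in $\omega_p\setminus\omega_{p_0}$, and it is $2$ otherwise. The states are independent with law $\mu=(p_0,\,p-p_0,\,1-p)$.

\begin{Lemma}\label{lem:three}
Suppose that all entries of $\mu$ are at least $\eta>0$. For $i=1,2,3$ let $x_i$ be a vertex of $\Gamma$, and let $\mathcal A_i$ be a measurable family of infinite subgraphs of $\Gamma$, closed under passing to larger subgraphs. Say that $x_i$ is \emph{anchored} if its cluster in $\omega_{p_0}$ belongs to $\mathcal A_i$. Let $D_{ij}$ be the event that $x_i$ and $x_j$ are anchored and lie in different clusters of $\omega_p$. Then
$$\PP(D_{12}\cap D_{13}\cap D_{23})\le\Big(\max_{i\ne j}\PP(D_{ij})\Big)^{1+\eta/31}.$$
\end{Lemma}

\begin{proof}
Put $D=D_{12}\cap D_{13}\cap D_{23}$, $t=\PP(D)$ and $q=\max\PP(D_{ij})$. We may assume that $t>0$. Let $\nu=\PP(\,\cdot\mid D)$ and $\delta=\log(q/t)\ge0$. For a random variable $X$, let $I(X)$ be the relative entropy of its law under $\nu$ with respect to its law under $\PP$. Then $I(X)\le I(X,Y)\le\log(1/t)$. We write $I(Y\mid X)=I(X,Y)-I(X)$.

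Let $K_i$ be the vertex set of the cluster of $x_i$ in $\omega_p$. Let $T_i$ consist of $K_i$ and the states of all edges with an endpoint in $K_i$. For $J\sub\{1,2,3\}$ put $T_J=(T_j)_{j\in J}$ and $K_J=\bigcup_{j\in J}K_j$. Under $\PP$, given $T_J$, the states of the edges with no endpoint in $K_J$ are independent with law $\mu$.

We first show that each $T_i$ carries nearly all the entropy. The event $D_{ij}$ is determined by $(T_i,T_j)$ and has $\nu$-probability $1$, so
\begin{equation}\label{eq:pair}
I(T_i,T_j)\ge\log(1/q).
\end{equation}
For a set of vertices $K$ not containing $x_1$, let $\theta(K)$ be the probability that $x_1$ is anchored after all edges with an endpoint in $K$ are deleted. Put $\theta(K)=0$ if $x_1\in K$. The function $\theta$ is decreasing, and
$$\PP(D\mid T_2,T_3)=\mathbf 1_{D_{23}}\,\theta(K_2\cup K_3),\qquad
\PP(D_{12}\mid T_2)=\mathbf 1_{\{x_2\text{ anchored}\}}\,\theta(K_2).$$
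The first formula gives $I(T_2,T_3)=\EE_\nu\log\big(\theta(K_2\cup K_3)/t\big)$. By \eqref{eq:pair},
$$\EE_\nu\log\theta(K_2)\ge\EE_\nu\log\theta(K_2\cup K_3)\ge-\delta.$$
The function $g=\PP(D_{12}\mid T_2)/\PP(D_{12})$ of $T_2$ has $\PP$-mean $1$, so Gibbs' inequality gives $I(T_2)\ge\EE_\nu\log g\ge\log(1/q)-\delta$. By symmetry,
\begin{equation}\label{eq:single}
I(T_i)\ge\log(1/q)-\delta\qquad(i=1,2,3).
\end{equation}
Since no entropy exceeds $\log(1/t)=\log(1/q)+\delta$, \eqref{eq:pair} and \eqref{eq:single} imply
\begin{equation}\label{eq:cond}
I(T_1\mid T_2)\le2\delta,\qquad I(T_1\mid T_3)\le2\delta,\qquad I(T_1\mid T_2,T_3)\le\delta.
\end{equation}

Next we bound $I(T_1)$ from above. Enumerate the edges of $\Gamma$ and explore $K_1$ as follows. At step $n$ take the first unexamined edge $e_n$ with an endpoint already known to lie in $K_1$, and reveal its state $\xi_n$. Let $y_n$ be its other endpoint, chosen by a fixed rule if both endpoints are known to lie in $K_1$. The variables $T_1$ and $(\xi_n)_{n\ge1}$ determine each other, and $\nu$-almost surely the exploration never stops. Let $\mathcal F_n$ be the $\sigma$-field generated by $\xi_1,\dots,\xi_n$. For $J\sub\{2,3\}$ define
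$$v_n^J=\EE_\nu\big[\mathbf 1_{\{y_n\notin K_J\}}\,([\xi_n]-\mu)\;\big|\;\mathcal F_{n-1}\big]\in\mathbb R^3,$$
where $[\xi]$ is the point mass at the state $\xi$.

By the chain rule, $I(T_1\mid T_J)$ is the sum over $n$ of the $\nu$-expected relative entropies between the conditional laws of $\xi_n$, given $\mathcal F_{n-1}$ and $T_J$, under $\nu$ and under $\PP$. Under $\nu$ the set $K_1$ is disjoint from $K_J$. So if $y_n\notin K_J$, then $e_n$ has no endpoint in $K_J$ and the conditional law under $\PP$ is $\mu$. The inequalities of Pinsker and Jensen now give
\begin{equation}\label{eq:pinsker}
\sum_n\EE_\nu\|v_n^J\|_1^2\le2\,I(T_1\mid T_J).
\end{equation}
Under $\nu$ the sets $K_2$ and $K_3$ are also disjoint, and therefore
$$1=\mathbf 1_{\{y_n\notin K_2\}}+\mathbf 1_{\{y_n\notin K_3\}}-\mathbf 1_{\{y_n\notin K_2\cup K_3\}}.$$
Thus $v_n^{\emptyset}=v_n^{\{2\}}+v_n^{\{3\}}-v_n^{\{2,3\}}$, and by \eqref{eq:cond} and \eqref{eq:pinsker}
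$$\sum_n\EE_\nu\|v_n^\emptyset\|_1^2\le3(4\delta+4\delta+2\delta)=30\delta.$$
The relative entropy of a law $\rho$ with respect to $\mu$ is at most $\sum_s(\rho_s-\mu_s)^2/\mu_s\le\|\rho-\mu\|_1^2/\eta$. Hence the chain rule gives $I(T_1)\le30\delta/\eta$. Comparing with \eqref{eq:single} we get $\delta\ge\frac{\eta}{31}\log(1/q)$, which is the assertion.
\end{proof}

The next lemma comes from counting the edges of a forest inside a finite set. In percolation this count goes back to Burton and Keane \cite{BK}, and it is used in a similar way in \cite{HH}. The second half of the proof is an argument of Grimmett and Piza \cite{GP}.

\begin{Lemma}\label{lem:tail}
Let $G$ be non-amenable, let $\Lambda$ be a tube and let $0<p_1<p_0<1$. Suppose that $\omega_{p_1}\cap\Lambda$ almost surely has infinitely many infinite clusters. Then there are $c>0$ and $\lambda>1$ such that, for all large $r$, any ball of radius $r$ in $\Lambda$ misses all infinite clusters of $\omega_{p_0}\cap\Lambda$ with probability at most $\exp(-c\lambda^r)$.
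\end{Lemma}

\begin{proof}
We work inside $\Lambda$. Call a vertex a \emph{trifurcation} if deleting it splits its cluster in $\omega_{p_1}$ into pieces of which at least three are infinite. By the usual local modification \cite{BK}, \cite[Chapter~7]{LP}, some vertex $v$ is a trifurcation with probability $\kappa>0$. Let $A$ be a finite subset of the orbit $Gv$. Let $H(\omega)$ be the least number of edges whose removal from $\omega$ leaves all of $A$ in finite clusters.

Choose a spanning tree in each cluster of $\omega_{p_1}$, and let $\mathcal F$ be the union of all bi-infinite simple paths in these trees. Every vertex of the forest $\mathcal F$ has degree at least $2$, and every trifurcation is a vertex of $\mathcal F$ of degree at least $3$. Remove $H(\omega_{p_1})$ edges as in the definition of $H$, and let $W$ be the finite set of vertices of $\mathcal F$ that remain connected to $A$. All edges of $\mathcal F$ leaving $W$ have been removed, and at most $|W|$ edges of $\mathcal F$ have both ends in $W$. Hence
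$$H(\omega_{p_1})\ge\sum_{x\in W}\deg_{\mathcal F}(x)-2|W|\ge|\{x\in A: x\text{ is a trifurcation}\}|.$$
As $H$ is increasing, $\EE H(\omega_s)\ge\kappa|A|$ for all $s\ge p_1$.

Let $D_n$ be the event that no open path joins $A$ to a vertex at distance $n$ from $A$. It is decreasing and depends on finitely many edges. Let $N$ count the open ones among these edges, and let $H_n\ge H$ be the least number of edges whose removal makes $D_n$ occur. The function $N-H_n$ is increasing and $H_n=0$ on $D_n$. Write $f(s)=\PP(\omega_s\in D_n)$. For $p_1\le s\le p_0$, Harris' inequality gives
$$s(1-s)f'(s)=\operatorname{Cov}_s(N,\mathbf 1_{D_n})\le\operatorname{Cov}_s(H_n,\mathbf 1_{D_n})\le-\kappa|A|f(s).$$
So $f(p_0)\le\exp(-c|A|)$ with $c=4\kappa(p_0-p_1)$. Letting $n\to\infty$, the same bound holds for the probability that $A$ misses all infinite clusters of $\omega_{p_0}$. Finally, $G$ has exponential growth, so for some $\lambda>1$ and all large $r$ every ball of radius $r$ contains at least $\lambda^r$ points of $Gv$.
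\end{proof}

Now let $G$ be finitely presented and let $\Lambda$ be a tube. Since $\Lambda$ is quasi-isometric to $G$, there is $\ell$ such that the set $\mathcal C$ of cycles of length at most $\ell$ spans the cycle space of $\Lambda$ over $\mathbb R$. Let $0<p_0<p<1$, and assume that $\omega_{p_0}\cap\Lambda$ almost surely has an infinite cluster. For the rest of this section a vertex is \emph{anchored} if it lies in an infinite cluster of $\omega_{p_0}\cap\Lambda$. This is a condition of the kind allowed in Lemma~\ref{lem:three}.

For $x\in\Lambda$ let $\pi(x)$ be the anchored vertex closest to $x$ in $\Lambda$. Let $\mathcal C_3$ be the set of cycles in $\mathcal C$ whose vertices are mapped by $\pi$ into at least three different clusters of $\omega_p$. Let $B$ be the set of edges of $\Lambda$ which have state $1$, have both endpoints anchored, and lie on no cycle of $\omega_p$. Here the clusters and cycles of $\omega_p$ are taken in the whole of $\Gamma$. Thus $B$ is an invariant forest, and it remains a forest when the clusters of $\omega_{p_0}$ are contracted.

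\begin{Proposition}\label{prop:Betti}
In this situation $\beta_1(G)\ge\dens(B)-\dens(\mathcal C_3)$.
\end{Proposition}

\begin{proof}
Let $V$ and $E$ be the sets of vertices and edges of $\Lambda$. Functions on edges and cycles are understood to change sign with the orientation. We use the von Neumann dimension of invariant closed subspaces of $\ell^2(V)$, $\ell^2(E)$, $\ell^2(\mathcal C)$ and their direct sums, that is, the dimension over $L^\infty(\Omega)\rtimes G$, where $\Omega$ is the space of labels (see \cite{Ga,Lu}). It is monotone, it satisfies the rank--nullity formula for uniformly bounded invariant operators, and $\dim\ell^2(A)=\dens(A)$. The space $\mathcal Z\sub\ell^2(E)$ of functions with zero sum around every cycle satisfies
\begin{equation}\label{eq:Z}
\dim\mathcal Z=\dens(V)+\beta_1(G).
\end{equation}

If $x$ and $y$ lie in the same cluster of $\omega_p$, let $h(x,y)$ be the formal sum of the oriented edges of $B$ on an open path from $x$ to $y$. It does not depend on the path, because edges of $B$ lie on no open cycle. For an oriented edge $e=(x,y)$ of $\Lambda$, let $K$ and $K'$ be the clusters of $\pi(x)$ and $\pi(y)$ in $\omega_p$. Using Lemma~\ref{lem:meet}, put
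$$w(e)=\begin{cases}
h(\pi(x),\pi(y))&\text{if }K=K',\\
h(\pi(x),m(K,K'))+h(m(K',K),\pi(y))&\text{if }K\ne K'.
\end{cases}$$
This is a finite sum of edges of $B$ with coefficients $\pm1$, and it has the following properties.
\begin{enumerate}
\item If $e$ lies in an infinite cluster of $\omega_{p_0}\cap\Lambda$, then $w(e)=0$.
\item If $e\in B$, then $w(e)=e$.
\item The sum of $w$ around any cycle in $\mathcal C\setminus\mathcal C_3$ is zero.
\end{enumerate}
The first two are immediate, as is the third when $\pi$ maps the cycle into one cluster. Suppose that it maps the cycle into two clusters $K,K'$. Put $f(x)=h(m(K,K'),\pi(x))$ if $\pi(x)\in K$, and $f(x)=h(m(K',K),\pi(x))$ if $\pi(x)\in K'$. Then $w(x,y)=f(y)-f(x)$ along the cycle, which proves (3).

Fix $N\ge1$. Put $w_N(e)=w(e)$ if the support of $w(e)$ is within $\Lambda$-distance $N$ of $e$, and $w_N(e)=0$ otherwise. Then $w_N$ still satisfies (1) and (2). Let $\mathcal D_N$ consist of $\mathcal C_3$ together with the cycles in $\mathcal C$ containing an edge on which $w_N\ne w$. By dominated convergence, $\dens(\mathcal D_N)\to\dens(\mathcal C_3)$ as $N\to\infty$.

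Define $\Phi\colon\ell^2(V)\oplus\ell^2(B)\to\ell^2(E)$ by
$$\Phi(\varphi,\psi)(x,y)=\varphi(y)-\varphi(x)+\psi(w_N(x,y)),$$
where $\psi$ is extended linearly to formal sums. This operator is invariant and uniformly bounded. It is also injective. Indeed, let $\Phi(\varphi,\psi)=0$. By (1), $\varphi$ is constant on each infinite cluster of $\omega_{p_0}\cap\Lambda$. Being square summable, it vanishes at all anchored vertices. By (2), $\psi=0$. Hence $\varphi$ is constant on $V$, and so $\varphi=0$.

The closure $\mathcal W$ of the image of $\Phi$ therefore has dimension $\dens(V)+\dens(B)$. By (3), its elements have zero sum around all cycles in $\mathcal C\setminus\mathcal D_N$. So the kernel of the map $\mathcal W\to\ell^2(\mathcal D_N)$ given by summation around cycles is contained in $\mathcal Z$. It follows that
$$\dim\mathcal Z\ge\dens(V)+\dens(B)-\dens(\mathcal D_N).$$
Let $N\to\infty$ and compare with \eqref{eq:Z}.
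\end{proof}

\begin{Theorem}\label{thm:zero}
Let $G$ be a finitely presented non-amenable group with $\beta_1(G)=0$. Then $G$ is an obstacle to uniqueness. In particular, no Cayley graph of $G$ has a unique infinite cluster at $p_u$.
\end{Theorem}

\begin{proof}
Suppose that, for some $\Gamma$, the group $G$ has uniqueness at $p_*=p_u(G;\Gamma)$. Groups with infinitely many ends have $\beta_1>0$, so $G$ is one-ended, and $p_*<1$ by Lemma~\ref{lem:BB}.

\vskip .12cm
\emph{Step 1. There are a tube $\Lambda$ and $p_1<p_*$ such that $\omega_{p_1}\cap\Lambda$ almost surely has infinitely many infinite clusters.}

To find an infinite cluster we argue as in \cite{BLPS}. Assume that $\omega_p\cap\Gamma_L$ almost surely has only finite clusters, for all $L$ and all $p<p_*$. Let $K$ be the cluster of $\omega_{p_*}$ which has infinite intersection with $G$, and for $x\in G$ let $\rho(x)$ be the closest point of $K\cap G$. By mass transport the fibres of $\rho$ are finite. Write $x\sim y$ if $\rho(x)$ and $\rho(y)$ are connected in $\omega_p\cap\Gamma_L$. This is an invariant partition of $G$ into finite sets. Let $S$ be a finite symmetric generating set of $G$ and let $Q$ be the class of $1$. Mass transport gives
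$$\EE\sum_{s\in S}\frac{|Qs\setminus Q|}{|Q|}=\sum_{s\in S}\PP(1\not\sim s).$$
The right side tends to $0$ as $p\uparrow p_*$ and $L\to\infty$, contradicting the non-amenability of $G$.

So for some tube $\Lambda$ and some $p_1<p_*$ there is an infinite cluster in $\omega_{p_1}\cap\Lambda$ with positive probability. The number of such clusters is almost surely constant, and equal to $1$ or $\infty$ \cite[Chapter~7]{LP}. If it were $1$, then by Harris' inequality and Lemma~\ref{lem:LRO} the group $G$ would have uniqueness at $p_1<p_*$. This completes Step 1.

\vskip .12cm
Fix $p_0,p_2$ with $p_1<p_0<p_2<p_*$, and put $\eta=\min(p_0,\,p_2-p_0,\,1-p_*)$. The parameter $p$ will range over $[p_2,p_*)$, and no constant below depends on it. Put $u=u(p)=\dens(B)$. For $x,y\in\Lambda$ let $q(x,y)$ be the probability that $x$ and $y$ are anchored and lie in different clusters of $\omega_p$.

\vskip .12cm
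\emph{Step 2. There is $C\ge1$ such that $q(x,y)\le C^ku$ whenever $x$ and $y$ are at distance $k$ in $\Lambda$.}

We may assume that $k\ge1$. Fix a geodesic $\gamma$ of $\Lambda$ from $x$ to $y$, and consider a configuration counted by $q(x,y)$. Among the anchored vertices on $\gamma$ there are two consecutive ones, $x'$ and $y'$, in different clusters of $\omega_p$. Let $\gamma'$ be the part of $\gamma$ from $x'$ to $y'$, and let $e$ be its last edge. Give $e$ state $1$, give the other edges of $\gamma'$ state $0$, and give state $2$ to all remaining edges of $\Gamma$ at interior vertices of $\gamma'$.

None of the altered edges lay in an infinite cluster of $\omega_{p_0}\cap\Lambda$. Hence $x'$ and $y'$ are still anchored, and so both endpoints of $e$ are anchored. Apart from $e$, the new $\omega_p$ is obtained from the old one by deleting edges and attaching a pendant path at $x'$. Thus $e$ lies on no open cycle, and $e\in B$. All changes were made among the at most $d(k+1)$ edges meeting $\gamma$. Conditioning on the states of the other edges, we obtain
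$$\eta^{d(k+1)}q(x,y)\le\PP(\gamma\text{ contains an edge of }B)\le2ku,$$
and Step 2 follows.

\vskip .12cm
\emph{Step 3. We have $u(p)>0$, and $u(p)\to0$ as $p\uparrow p_*$.}

If $u(p)=0$, then by Step 2 all anchored vertices lie in one cluster of $\omega_p$. Harris' inequality and Lemma~\ref{lem:LRO} would then give uniqueness at $p<p_*$.

Next, almost surely every infinite cluster of $\omega_{p_0}\cap\Lambda$ has infinite intersection with $G$. Indeed, suppose that it has infinitely many vertices at distance $j\ge1$ from $G$. Its exploration then examines infinitely many edges between distances $j$ and $j-1$, each open with conditional probability $p_0$. So it has infinitely many vertices at distance $j-1$, and we continue by induction.

Uniqueness at $p_*$ now implies that all anchored vertices lie in one cluster of $\omega_{p_*}$. Hence $q(x,y)\to0$ as $p\uparrow p_*$, for all $x,y$. For an edge $e=\{x,y\}$ of $\Lambda$, changing the state of $e$ from $1$ to $2$ shows that $\PP(e\in B)=\frac{p-p_0}{1-p}\,q(x,y)$. Therefore $u(p)\to0$.

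\vskip .12cm
\emph{Step 4. We have $\dens(\mathcal C_3)=o(u)$ as $p\uparrow p_*$.}

Let $\gamma\in\mathcal C$ pass through a vertex $x$, let $r$ be large, and put $R=r+2\ell$. If the ball of radius $r$ about $x$ in $\Lambda$ contains an anchored vertex, then $\pi$ maps $\gamma$ into the ball of radius $R$ about $x$. If moreover $\gamma\in\mathcal C_3$, the latter ball contains three anchored vertices in different clusters of $\omega_p$. By Lemma~\ref{lem:tail}, Lemma~\ref{lem:three} and Step 2,
$$\PP(\gamma\in\mathcal C_3)\le\exp(-c\lambda^r)+d^{3R+3}\,\big(C^{2R}u\big)^{1+\eta/31}.$$
Take $r=\lceil\sqrt{\log(1/u)}\,\rceil$. As $u\to0$, the first term is eventually at most $u^2$, and the second is $u^{1+\eta/31-o(1)}$. Since $\mathcal C$ has finitely many orbits, Step 4 follows.

\vskip .12cm
By Steps 3 and 4 there is $p$ with $\dens(\mathcal C_3)<\dens(B)$. Proposition~\ref{prop:Betti} gives $\beta_1(G)>0$, contrary to our assumption.
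\end{proof}

\section{Obstacles with positive first $L^2$-Betti number}

In the groups below the interface between two clusters is a forest which is forced to branch. Counting its edges shows that three clusters meet about as often as two do, and Lemma~\ref{lem:three} does the rest.

\begin{Theorem}\label{thm:positive}
Let $n\ge4$ and
$$G=\big\la\, a_i,z_i\ \ (i\in\ZZ/n\ZZ)\ \big|\ a_i^3=[z_i,a_i]=[z_i,a_{i+1}]=1\,\big\ra.$$
Then $\beta_1(G)\ge n/3-1>0$, and $G$ is an obstacle to uniqueness. Every Cayley graph of $G$ has infinitely many infinite clusters at $p_u$.
\end{Theorem}

\begin{proof}
Put $A_i=\la a_i\ra$, $P_i=A_i*A_{i+1}$, $H_i=P_i\times\la z_i\ra$ and $F=A_1*\dots*A_n$. The group $G$ is obtained from $F$ by amalgamating each $H_i$ along $P_i$. We have $\beta_1(F)=2n/3-1$, $\beta_1(P_i)=1/3$ and $\beta_1(H_i)=0$. The Mayer--Vietoris sequence in $L^2$-homology gives
$$\beta_1(G)\ge\beta_1(F)+\sum_i\beta_1(H_i)-\sum_i\beta_1(P_i)=n/3-1.$$

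The group $G$ is one-ended. To see this, let it act on a tree without inversions and with finite edge stabilizers. Each $H_i$ is one-ended, so it fixes a vertex $v_i$. Since $A_i\le H_{i-1}\cap H_i$, the element $a_i$ fixes the segment $[v_{i-1},v_i]$. These segments form a closed path, so an edge lying on one of them lies on another. Such an edge would be fixed by an infinite group $A_i*A_j$. Hence all the $v_i$ coincide and $G$ fixes a vertex. Stallings' theorem now shows that $G$ has one end.

Suppose that, for some $\Gamma$, the group $G$ has uniqueness at $p_*=p_u(G;\Gamma)$. By Lemma~\ref{lem:BB}, $p_*<1$. By Lemma~\ref{lem:LRO} each $H_i$ has uniqueness at $p_*$. As $H_i$ is an obstacle by Theorem~\ref{thm:zero}, we get $p_u(H_i;\Gamma)<p_*$. Fix
$$\max_ip_u(H_i;\Gamma)<p_0<p_2<p_*,\qquad\eta=\min(p_0,\,p_2-p_0,\,1-p_*),$$
and let $p$ range over $[p_2,p_*)$. For $g\in G$, exactly one cluster of $\omega_{p_0}$ has infinite intersection with $gH_i$. Let $K(gH_i)$ be the cluster of $\omega_p$ containing it.

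Call the coset $gA_i$ \emph{split} if $K(gH_{i-1})\ne K(gH_i)$, and in that case call this unordered pair of clusters its \emph{type}. Call $g\in G$ a \emph{triple point} if at least three of the clusters $K(gH_1),\dots,K(gH_n)$ are distinct. Put
$$q=\sum_i\PP(A_i\text{ is split}),\qquad t=\PP(1\text{ is a triple point}).$$
Let $\theta\in(0,1)$ be the minimum over $i$ of the probability that the cluster of $1$ in $\omega_{p_0}$ has infinite intersection with $H_i$.

Uniqueness at $p_*$ implies that $q\to0$ as $p\uparrow p_*$. On the other hand $q>0$. Otherwise, since the $H_i$ generate $G$, all the clusters $K(gH_i)$ would coincide. By Harris' inequality any two points of $G$ would be connected with probability at least $\theta^2$, and Lemma~\ref{lem:LRO} would give uniqueness at $p<p_*$.

We claim that
\begin{equation}\label{eq:branch}
q\le3nt.
\end{equation}
Let $\mathcal F$ be the bipartite graph in which each $g\in G$ is joined to the cosets $gA_1,\dots,gA_n$. Since $F$ is the free product of the $A_i$, this graph is a forest. Fix a tube, and let each split coset $gA_i$ send a unit mass to the vertex $m(K(gH_{i-1}),K(gH_i))$ of Lemma~\ref{lem:meet}. Almost surely every vertex receives finite mass, so there are only finitely many split cosets of each type.

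Let $W$ be the set of all split cosets of one type. Let $N\sub G$ be the set of their neighbours in $\mathcal F$, and let $N_3$ be the set of triple points in $N$. The finite forest spanned by $W\cup N$ has $3|W|$ edges, so $|W|+|N|\ge3|W|$. That is,
$$|N|\ge2|W|.$$
If $g\in N\setminus N_3$, the cyclic sequence $K(gH_1),\dots,K(gH_n)$ takes exactly two values and so changes value at least twice. Thus $g$ has at least two neighbours in $W$. Counting the same edges again,
$$3|W|\ge2|N|-|N_3|\ge4|W|-|N_3|,$$
whence $|N_3|\ge|W|$. For every type, let each coset in $W$ divide a unit mass equally among $N_3$. A triple point receives at most $1$ from each of at most $n$ types. The split cosets have density $q/3$, so mass transport gives \eqref{eq:branch}.

It remains to bound $t$ from above. Say that $x\in H_i$ is \emph{$i$-anchored} if its cluster in $\omega_{p_0}$ has infinite intersection with $H_i$. In that case $x\in K(H_i)$. The action of the infinite group $H_i$ on the labels is mixing. So for every $k$ there is a $k$-element set $Y_i\sub H_i$ such that the probability that $Y_i$ has no $i$-anchored point is at most $2(1-\theta)^k$.

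Suppose that $1$ is a triple point and that every $Y_i$ has an $i$-anchored point. Then three of these points, taken from three different sets $Y_i$, lie in different clusters of $\omega_p$. For fixed $x\in Y_i$ and $y\in Y_j$, the probability that $x$ is $i$-anchored, $y$ is $j$-anchored and they lie in different clusters of $\omega_p$ is at most $\PP(K(H_i)\ne K(H_j))\le q$. By Lemma~\ref{lem:three},
$$t\le2n(1-\theta)^k+(nk)^3q^{1+\eta/31}.$$
Taking $k=\lceil\log^2(1/q)\rceil$ gives $t=o(q)$ as $p\uparrow p_*$, which contradicts \eqref{eq:branch}. Hence $G$ is an obstacle to uniqueness.

Finally, $\beta_1(G)>0$ implies that $p_c<p_u$ for every Cayley graph of $G$ \cite{Ga}. So the number of infinite clusters at $p_u$ is neither $0$ nor $1$, and it is therefore infinite.
\end{proof}

\end{document}
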